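\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\bb}{\mathbb}
\newcommand{\cal}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\dia}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\divv}{div}

\begin{document}
\title[An almost linear bound in Merel's theorem]{An Almost Linear Bound in Merel's Theorem for Elliptic Curves of Large Height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an elliptic curve over a number field of degree $d$ whose $j$-invariant has height at least $d^{3+\eps}$. We show that a rational point of prime order $p$ on $E$ satisfies $p\ll_\eps d^{1+\eps}$. This follows from the bound $dp^{1+\eps}$ for the height of any point of degree $d\le p^{1-\eps}$ on $X_1(p)$. Kato's theorem forces the Galois conjugates of such a point to satisfy many congruences with their Hecke translates. We bound these congruences using auxiliary functions on $X_1(p)\times X_1(p)$.
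\end{abstract}

\maketitle

\section{Introduction}
Let $E$ be an elliptic curve over a number field $K$ of degree $d$, and suppose that $E(K)$ contains a point of prime order $p$. Merel \cite{Mer96} proved that $p$ is bounded in terms of $d$, and Yap \cite{Yap26} has recently given a new proof. Both arguments use a formal immersion at the cusps, and so need $E$ to have bad reduction at every place above some small prime. This makes the bounds exponential, as in Oesterl\'e's $p\le(1+3^{d/2})^2$, see \cite{DKSS23}.
\par
The expected bound is $p\ll d$. It holds for CM curves \cite{Sil88}, and these show that the exponent $1$ cannot be lowered, see \cite{CP15}. Hindry--Silverman \cite{HS99} proved $p\ll d\log 2d$ when $j(E)$ is integral. We obtain the exponent $1+\eps$ for all curves whose height exceeds a small power of the degree. Let $h$ denote the absolute logarithmic Weil height.

\begin{theorem}\label{IntroTheorem1}
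For every $\eps>0$ there is an effective constant $C(\eps)$ with the following property. If $[K:\bb{Q}]=d$, if $E(K)$ has a point of prime order $p$, and if $h(j(E))\ge d^{3+\eps}$, then $p\le C(\eps)\,d^{1+\eps}$.
\end{theorem}

This is a consequence of the following theorem, which confines the height of any point of low degree on $X_1(p)$ to a short range.

\begin{theorem}\label{IntroTheorem2}
Let $\eps>0$ and let $p$ be a prime larger than an effective constant depending on $\eps$. Every non-cuspidal point $x\in X_1(p)(\overline{\bb{Q}})$ of degree $d\le p^{1-\eps}$ satisfies
$$p^2/d\ \ll\ h(j(x))\ \le\ d\,p^{1+\eps}.$$
\end{theorem}

The upper bound is the main result. It is known that $X_1(p)$ has only finitely many points of such degree, by Frey \cite{Fre94} and Abramovich \cite{Abr96}, but that argument uses Faltings' theorem and does not bound their height. The closest earlier work is by Parent \cite{Par18}, who combined the winding quotient with Mumford's gap principle. He obtained a bound $O(p^5\log p)$ for the height of quadratic points of $X_0(p)$ which do not come from $X_0^+(p)$, assuming a conjecture of Brumer on the size of the winding quotient. Derickx--Stoll \cite{DS25} obtain a linear bound for torsion primes from a conjecture on the non-vanishing of $L$-values. Theorem \ref{IntroTheorem2} needs no hypothesis of this kind.
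\par
According to \cite[\S1.4]{Tur26}, Alp\"oge has announced a proof of Vojta's conjecture, along with a form of Serre's uniformity which gives $p\ll d^4$. We do not use these results. Comparing the two sides of Theorem \ref{IntroTheorem2} already gives $p\ll_\eps d^{2+\eps}$ with no condition on the height.

\subsection{A simple case} Let's first sketch the argument for a rational point $x$ of large height $h$. By Kato's theorem, the class of $x$ in $J_1(p)(\bb{Q})\otimes\bb{R}$ only involves newforms with $L(f,1)=0$. It is thus almost killed by $\sum_n n^{-1}e^{-n/U}T_n$, where $U$ is slightly larger than $p$. Taking the N\'eron--Tate pairing with $x$, we get
$$\sum_{n\ge1}\frac{e^{-n/U}}{n}\langle T_nx,x\rangle\approx0.$$
The first term is about $h/6$. The other terms can only be negative because of congruences between $x$ and the points of $T_nx$. So we get a contradiction if there are few such congruences.

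\subsection{The general case} For a point of degree $d$, we must replace $x$ by the sum of its conjugates. There are now $d$ positive terms and $d^2$ pairs of conjugates. We have to show that on average, the congruences for one pair have size $o(h/d)$.
\par
To do so we use the space $W$ of functions on $X_1(p)\times X_1(p)$ with bounded poles which vanish to high order along the Hecke correspondences. If a pair $(x,y)$ satisfies many congruences, then the Taylor coefficients of these functions at $(x,y)$ are highly divisible. The usual difficulty is that a single auxiliary function may vanish to high order at $(x,y)$. We therefore take a determinant over all of $W$. We also use all pairs of conjugates and all of their diamond translates at the same time, which divides the error term by about $pd^2$.
\par
For this determinant to be non-zero, we need the Taylor coefficients to be linearly independent on $W$. This comes from a bound on the intersection of Hecke correspondences with an arbitrary curve in $X_1(p)\times X_1(p)$. Such a bound can gain at most the square root of the genus, which is the source of the range $d\le p^{1-\eps}$.

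\subsection{Further remarks} Our aim was to prove $p\ll_\eps d^{1+\eps}$ for all elliptic curves, and we have not achieved this. Theorem \ref{IntroTheorem2} only shows that a counterexample has height between about $p^2/d$ and $dp$. We also treat only torsion of prime order.
\par
Most of the tools are adapted from elsewhere. The use of the height pairing follows Mumford \cite{Mum65}, the auxiliary divisors follow Vojta \cite{Voj91}, and the determinant is a form of Bost's slope inequality \cite{Bos96}. The sum above is a first moment of $L$-values, as in Duke \cite{Duk95}, weighted by heights. Our treatment of non-special curves uses an argument of Edixhoven \cite{Edi98}. The lower bound in Theorem \ref{IntroTheorem2} is close in spirit to \cite{HS99} and to Runge's method as used by Bilu--Parent \cite{BP11}.

\subsection{AI Disclosure} The proofs and the text of this paper were produced by an AI model. They have not been checked by a human reader.

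\section{Heights on $X_1(p)$}\label{sec: heights}
Throughout, $p$ is a large prime. Let $X=X_1(p)$, with open part $Y$ parametrizing pairs $(E,P)$, and let $J$ be its Jacobian. The map $j$ has degree $\nu=(p^2-1)/2$, and we put $H=j^*(\infty)$. There are $(p-1)/2$ cusps of width $1$, and $(p-1)/2$ cusps of width $p$. The latter are rational and are given by the Tate curves $(\bb{G}_m/z^{p\bb{Z}},z^a)$. We write $w_\fc$ for the width of a cusp $\fc$. We use \cite{DR73, KM85} for integral models.
\par
For a finite place $v$ of $\bb{Q}$ let $\vphi_v=\log\max(1,|j|_v)$, and let $\vphi_\infty=\frac12\log(1+|j|^2)$. When we sum a local quantity attached to points defined over a number field $L$, the symbol $\sum_v$ includes an average over the embeddings $L\to\bb{C}_v$. We put $h(x)=\sum_v\vphi_v(x)$, and $h(\fc)=0$ at the cusps. Then $0\le h(x)-h(j(x))\le1$.
\par
These functions define an adelic metric on $H$. Let $\mu_v$ be its curvature divided by $\nu$, a probability measure on the analytic space of $X$ over $\bb{C}_v$. Let $g_v(x,y)$ be the symmetric Green function of $\mu_v$, normalized to have mean zero in each variable. For a non-zero $f\in H^0(X,kH)$ we have Jensen's formula
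\begin{equation}\label{eq: Jensen}
\log|f(y)|_v-k\vphi_v(y)=-g_v(\divv f+kH,y)+\int(\log|f|_v-k\vphi_v)\,d\mu_v.
\end{equation}
We identify a point $x$ with the class of $x-H/\nu$ in $J(\overline{\bb{Q}})\otimes\bb{R}$. By Manin--Drinfeld, the cusps have class zero. Let $\langle\,,\rangle$ be the N\'eron--Tate pairing, $|x|^2=\langle x,x\rangle$, and $i(x,y)=\sum_vg_v(x,y)$. Our metric on $H$ has self-intersection $\nu/2$, so the arithmetic Hodge index theorem \cite{Zha93} gives, for $x\ne y$,
\begin{equation}\label{eq: Pairing}
\langle x,y\rangle=-i(x,y)+\frac{h(x)+h(y)-1/2}{\nu}.
\end{equation}
If $j(x)\ne0,1728,\infty$, we define $g_v(x,x)=\lim_{y\to x}\big(g_v(x,y)+\log|j(x)-j(y)|_v\big)$. Applying \eqref{eq: Jensen} to $j-j(x)$ gives
\begin{equation}\label{eq: Fibre}
\sum_{j(x')=j(x)}g_v(x',x)=2\vphi_v(x)-\tfrac12\mathbf{1}_{v=\infty}.
\end{equation}
Since a fibre of $j$ has class zero, it follows that \eqref{eq: Pairing} also holds for $x=y$.

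\begin{proposition}\label{Green1}
For $x\neq y$ we have $g_v(x,y)\ge-c_v$, where $c_v=0$ for $v\ne p,\infty$ and $0\le c_p,c_\infty\ll p^{-2}\log p$.
\end{proposition}

\begin{proof}
For $v\ne p,\infty$, the curve has a smooth model which is finite over the $j$-line, and $g_v$ is the intersection number on this model.
\par
For $v=p$, the measure $\mu_p$ is supported on the two points $\zeta_1,\zeta_2$ corresponding to the Igusa components of the semistable model over $\bb{Z}_p[\zeta_p]$. They are joined by $\gg p$ edges, one for each supersingular $j$-invariant, and each edge has length $O(p^{-1}\log p)$. So the effective resistance between them is $O(p^{-2}\log p)$. This resistance bounds $|g_p(x,\zeta_1)-g_p(x,\zeta_2)|$. The function $g_p(x,\cdot)$ has mean zero and attains its minimum on the support of $\mu_p$, which gives the claim.
\par
For $v=\infty$, consider the Laplacian for the area form $\nu\mu_\infty$ pulled back from the sphere, and let $K_t\ge0$ be its heat kernel. With a suitable normalization, $g_\infty=\int_0^\infty(K_t-1/\nu)\,dt$. The sum of $K_1(x,\cdot)$ over a fibre of $j$ is a value of the heat kernel of the sphere, so $K_1\ll1$. Our area form is at most an absolute constant times the hyperbolic one, and the Dirichlet energy is conformally invariant. Hence Selberg's bound $\lambda_1\ge3/16$ \cite{Sel65} gives an absolute spectral gap $\lambda>0$, and $|K_t-1/\nu|\ll e^{-\lambda t}$ for $t\ge1$. We use this for $t\ge\lambda^{-1}\log\nu$, and $K_t\ge0$ for smaller $t$.
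\end{proof}

We write $c=c_p+c_\infty$. Let $\bb{D}\subset X^{\mathrm{an}}_{\bb{C}_v}$ be an open disc with Green function $G_\bb{D}$. Suppose that $\nu\mu_v$ vanishes on $\bb{D}$ if $v$ is finite, and has a potential of absolutely bounded oscillation on $\bb{D}$ if $v=\infty$. After increasing $c_\infty$ by $O(1/\nu)$, the minimum principle gives
\begin{equation}\label{eq: Disc}
g_v(x,y)\ge G_\bb{D}(x,y)-c_v\qquad(x,y\in\bb{D}).
\end{equation}
We will apply this to three kinds of discs.
\par
First, let $j(x)\ne0,1728,\infty$. The cover $j$ splits over the open disc with centre $j(x)$ and radius
$$\rho_v(x)=\theta_v\min(|j(x)|_v,|j(x)-1728|_v),$$
where $\theta_\infty=1/2$, $\theta_v=p^{-2}$ for $v\mid6p$, and $\theta_v=1$ otherwise. For finite $v\nmid6p$ this holds because the cover has good reduction and is tame. For $v\mid6p$ it is the theorem of Dwork--Robba \cite{DwR79}, by which an \'etale cover of degree $\nu$ of the open unit disc splits over the disc of radius $1/(2\nu)$. Note that
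\begin{equation}\label{eq: Radius}
-\sum_v\log\rho_v(x)\le2h(x)+O(\log p).
\end{equation}
\par
Second, put $A_\infty=10^4$ and $A_v=1$ otherwise. The locus $|j|_v>A_v$ is a union of discs, one for each cusp $\fc$. Each has a coordinate $z$ with $|z|^{w_\fc}=A_v/|j|_v$, in which the fibres of $j$ are the orbits of the $w_\fc$-th roots of unity.
\par
Third, for $v=p,\infty$, the loci $|j|_v<p^{-6}$ and $|j-1728|_v<p^{-6}$ are unions of discs on which $j$, respectively $j-1728$, is a multiple of $z^3$, respectively $z^2$. For $v=p$ this follows from Dwork--Robba after extracting the corresponding root.
\par
Let $h_\fc(x)$ be the part of $\sum_v\log^+(|j(x)|_v/A_v)$ coming from the places where $x$ lies in the disc around $\fc$. Then $\sum_\fc h_\fc(x)=h(x)+O(1)$. Since $\langle x,\fc\rangle=0$, we deduce from \eqref{eq: Pairing} and \eqref{eq: Disc} that
\begin{equation}\label{eq: Cusp}
h_\fc(x)/w_\fc\le i(x,\fc)+c\ll p^{-2}(h(x)+\log p).
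\end{equation}

\begin{proposition}\label{SelfPairing1}
If $x\in Y(\overline{\bb{Q}})$ has $h(x)\ge p$, then $h(x)/7\le|x|^2\le3h(x)$.
\end{proposition}

\begin{proof}
On the first kind of disc, \eqref{eq: Disc} gives $g_v(x,x)\ge\log\rho_v(x)-c_v$. With \eqref{eq: Radius} this proves the upper bound.
\par
For the lower bound we claim that
\begin{multline*}
\sum_{\substack{j(x')=j(x)\\x'\ne x}}g_v(x',x)\ge\frac23\log^+\frac1{|j(x)|_v}+\frac12\log^+\frac1{|j(x)-1728|_v}\\
+\Big(1-\frac1w\Big)\log^+\frac{|j(x)|_v}{A_v}-O(\mathbf{1}_{v\in\{p,\infty\}}\log p),
\end{multline*}
where $w$ is the width of the cusp whose disc contains $x$, if there is one. For $v\ne p,\infty$, the number $g_v(x,x)$ is the logarithm of the norm of $dj$ on the smooth model. The claim is then an equality, by \eqref{eq: Fibre} and the Kodaira--Spencer isomorphism, which identifies $dj$ with $\pm c_4^2c_6/\Delta$. For $v=p,\infty$ we use \eqref{eq: Disc} on the second and third kinds of disc, where
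$$\sum_{\zeta^e=1,\ \zeta\ne1}G_\bb{D}(z,\zeta z)\ge-(e-1)\log|z|-\log e.$$
The constants $c_v$ contribute $O(\log p)$ over the whole fibre. This proves the claim.
\par
We now sum over $v$ and use \eqref{eq: Fibre} and \eqref{eq: Cusp}. This gives
$$-i(x,x)\ge\Big(\frac23+\frac12+1-2\Big)h(x)-O\big(h(x)/p+\log p\big),$$
and the lower bound follows.
\end{proof}

\section{Curves on $X_1(p)\times X_1(p)$}\label{sec: curves}
In this section we work over $\bb{C}$ and identify correspondences with divisors on $X\times X$. Let $T_n(E,P)=\sum_C(E/C,P)$, where $C$ runs over the subgroups of order $n$ meeting $\langle P\rangle$ trivially. Let $C_n$ be the part where $C$ is cyclic, and let $\dia{a}(E,P)=(E,aP)$. For $p\nmid m$, the curve $\Gamma_{m,a}=\dia{a}C_m$ is irreducible and both its projections have degree $\psi(m)=m\prod_{\ell\mid m}(1+1/\ell)$. For $p\nmid n$ we have $T_n=\sum_{l^2m=n}\Gamma_{m,l}$.
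\par
If $Z$ and $Z'$ have bidegrees $(a,b)$ and $(a',b')$, we put $\deg Z=a+b$ and recall that
$$Z\cdot Z'=ab'+a'b-(Z,Z'),\qquad(Z,Z')=\Tr(Z^tZ'\mid H^1(X)).$$
The form $(\,,)$ is positive semidefinite, and we write $\|Z\|^2=(Z,Z)$. For irreducible $Z$, adjunction gives $-Z^2\ll p^2\deg Z$.

\begin{theorem}\label{Intersection1}
Let $B<p$ and $\mathbf{t}=\sum_{n\le B}T_n/n$. Let $Z\subset X\times X$ be an irreducible curve, and let $\mathbf{t}^{(Z)}$ be obtained from $\mathbf{t}$ by deleting the component $Z$ if it occurs. Then for every $\delta>0$,
$$\mathbf{t}^{(Z)}\cdot Z\ll_\delta p^{1+\delta}\deg Z.$$
\end{theorem}

We call $Z$ special if it is the closure of the image of the graph in $\bb{H}\times\bb{H}$ of some $\gamma\in\mathrm{GL}_2^+(\bb{Q})$. We begin with the other curves.

\begin{proposition}\label{NonSpecial1}
If $Z$ is irreducible, is not a fibre, is not special, and has $\deg Z\le p^2$, then $\|Z\|\ll(\log p)^{8}\deg Z$.
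\end{proposition}

\begin{proof}
For a prime $\ell\ne p$, consider the symmetric correspondences $A_1=\dia{\ell}^{-1}C_{\ell^2}$ and $A_2=\dia{\ell}^{-2}C_{\ell^4}$. Call $\ell$ bad if $Z$ is a component of $A_1ZA_1$ or of $A_2ZA_2$. We first show that there are $O(\log p)$ bad primes.
\par
Let $\tilde Z$ be an irreducible component of the preimage of $Z$ in $\bb{H}^2$. Let $G$ be its stabilizer in $\mathrm{PSL}_2(\bb{R})^2$ and $\Pi=G\cap\Gamma_1(p)^2$. We check, as in \cite{Edi98}, that $G$ is discrete. Its Lie algebra is normalized by $\Pi$, and both projections of $\Pi$ have finite index in $\Gamma_1(p)$. Since $Z$ is not a fibre, this Lie algebra is either zero or the graph of an automorphism of $\mathfrak{sl}_2$. In the second case $\tilde Z$ is the graph of a M\"obius transformation commensurating $\Gamma_1(p)$, and $Z$ would be special.
\par
So $G$ acts properly discontinuously on the normalization of $\tilde Z$. The quotient by $\Pi$ is the normalization of $Z\cap Y^2$, whose Euler characteristic is $O(p^4)$ by adjunction. A hyperbolic orbifold has area at least $\pi/21$, and hence $[G:\Pi]\ll p^4$. Each bad $\ell$ gives an element of $G$ whose first coordinate is a primitive integer matrix of determinant $\ell^2$ or $\ell^4$. Multiplying these over distinct sets of bad primes gives distinct cosets of $\Pi$. This proves our claim, and we may fix a prime $\ell\ll(\log p)^2$ which is not bad.
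\par
On the part of $H^1(X)$ belonging to a newform $f$ with character $\chi$, the operator $A_1$ acts by the real number $\alpha=a_\ell(f)^2\overline\chi(\ell)-\ell-1$, and $A_2$ acts by $\alpha^2-(\ell-1)\alpha-\ell(\ell+1)$. One of these has absolute value at least $1$.
\par
Both operators commute with every endomorphism of $J_\bb{C}$. Indeed, there are no CM forms of weight two and prime level. So the Galois representation of each $f$ remains irreducible on open subgroups \cite{Rib77}, and an endomorphism can only link $f$ to its twists by Dirichlet characters. The number $\alpha$ is unchanged by twisting. Now $Z\cdot A_iZA_i\ge0$ gives
$$\|A_iZ\|^2=(Z,A_iZA_i)\ll\ell^8(\deg Z)^2,$$
and $\|Z\|^2\le\|A_1Z\|^2+\|A_2Z\|^2$.
\end{proof}

For special curves we use the trace formula. Let $\Lambda(N,u)$ be the intersection number of the diagonal with the components of $\dia{u}^{-1}T_N$ other than the diagonal.

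\begin{proposition}\label{Trace1}
For $N\le p^3$ and $\delta>0$, we have
$$\Lambda(N,u)\ll_\delta p^\delta\Big(N+p\sqrt N\,\#\{s:\ s^2<4N,\ p\mid u^2-su+N\}\Big)+p\sum_{\substack{bb'=N\\b\equiv\pm u\ (p)}}\min(b,b').$$
\end{proposition}

\begin{proof}
We apply the Lefschetz formula, and sum the Eichler--Selberg formula \cite[Theorem 12.4.11]{CS17} against $\overline\chi(u)$ over the even characters $\chi$ modulo $p$. The identity term survives exactly when the diagonal is a component. It then contributes $(p^2-1)/12$ to the trace on $H^1$, which is more than minus the self-intersection of the diagonal, so it can be dropped. The elliptic and hyperbolic terms give the two sums shown, since for each $s$ the weighted sum of class numbers is $O(p^\delta\sqrt N)$. The remaining terms are $O(\sigma_1(N))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Intersection1}]
Both projections of $\mathbf{t}$ have degree at most $2B$, which deals with fibres. Distinct components of $\mathbf{t}$ intersect non-negatively, so
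$$\|\mathbf{t}\|^2\ll B^2+p^2\sum_{l^2m\le B}\frac{\psi(m)}{l^4m^2}\ll p^2\log p.$$
If $\deg Z>p^2$, then $\|Z\|\ll\deg Z$ by adjunction. In this case, and in the case of Proposition \ref{NonSpecial1}, we have $\mathbf{t}^{(Z)}=\mathbf{t}$ and we conclude by Cauchy--Schwarz.
\par
It remains to treat special $Z$ with $\deg Z\le p^2$, given by a primitive integer matrix $\gamma$ of determinant $m$. By the Iwahori--Bruhat decomposition, the double coset of $\gamma$ under the closure of $\Gamma_1(p)$ in $\mathrm{SL}_2(\bb{Z}_p)$ contains a monomial matrix.
\par
Suppose first that this matrix is antidiagonal. By strong approximation, $\dia{a}Z\dia{a}=Z$ for all $a$. So $Z$ is not a component of $\mathbf{t}$, and only the $O(p)$ newforms with $\chi^2=1$ contribute to $(\mathbf{t},Z)$. As $Z$ has operator norm at most $\deg Z$, we get
$$|(\mathbf{t},Z)|\ll\deg Z\sum_{\chi^2=1}\sum_f\Big|\sum_{n\le B}\frac{a_n(f)}n\Big|.$$
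The strip of width one above height $1/p$ injects into $Y_0(p)$. By Parseval, every $F\in S_2(p,\chi)$ therefore satisfies $\sum_{n\le p}|a_n(F)|^2/n\ll\|F\|_{\mathrm{Pet}}^2$. By duality and the Rankin--Selberg bound $\|f\|_{\mathrm{Pet}}^2\ll p^{1+\delta}$, the sum over $f$ of the squares of the inner sums is $O(p^{1+\delta}\log p)$. Cauchy--Schwarz gives the required bound.
\par
Suppose next that the matrix is diagonal. Then $Z$ or its transpose is a component of some $\dia{a}T_m$, and $m\le\deg Z$. For a component $\Gamma\ne Z$ of $T_n$, the number $\Gamma\cdot Z$ is the intersection of the diagonal with $Z^t\Gamma$, which does not contain the diagonal. We have $T_n^t=\dia{n}^{-1}T_n$ and $T_mT_n=\sum_{e\mid(m,n)}e\dia{e}T_{mn/e^2}$. Writing $m=em'$ and $n=en'$, we obtain
$$\mathbf{t}^{(Z)}\cdot Z\le\sum_{m'\mid m}\ \sum_{n'<p}\frac{\Lambda(m'n',u)}{n'},$$
where the unit $u$ depends on $m'$, and does not depend on $n'$ unless $p\mid m$.
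\par
If $m\ge p$, we use $\Lambda(N,u)\ll p^\delta(N+p\sqrt N)$ and find that the inner sum is $O(p^{1+\delta}m)$. If $m<p$, we restrict to a range $n_0\le n'<2n_0$ and sum each term of Proposition \ref{Trace1} over $n'$. The first term gives $O(p^{\delta}n_0^2m')$. For the others, there are three cases.
\begin{enumerate}
\item There are $O(\sqrt{n_0m'})$ values of $s$, and each determines $n'$. This gives $O(p^{1+\delta}n_0m')$.
\item If $b'\le b$, then $b'\ll\sqrt{n_0m'}$ and $b'$ leaves at most two values of $n'$. This gives $O(pn_0m')$.
\item If $b<b'$, then $b<p$ takes at most two values, and $n'$ is a multiple of $b/\gcd(b,m')$. This again gives $O(pn_0m')$.
\end{enumerate}
We divide by $n_0$, sum over the dyadic ranges and over $m'\mid m$, and rename $\delta$.
\end{proof}

\section{Bounding congruences between conjugates}\label{sec: congruences}
We now fix a small $\eps>0$ and put $\delta=\eps/100$. Implied constants may depend on $\eps$. Let $x_0\in Y(\overline{\bb{Q}})$ have degree $d\le p^{1-\eps}$ and height $h=h(x_0)\ge p$. It is not a CM point, since those satisfy $p-1\le6d$ \cite{Sil88}. Let $\cal{O}$ be its Galois orbit.
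\par
For $x,y\in\cal{O}$ and a non-negative combination $\Xi$ of Hecke correspondences, let $e_\Xi(x,y)$ be the multiplicity of $y$ in the divisor $\Xi x$. We put
$$I_\Xi(x,y)=\sum_{y'\in\Xi x,\ y'\ne y}\big(i(y',y)+c\big),$$
where the points are counted with multiplicity. Every term is non-negative, and by \eqref{eq: Pairing},
\begin{equation}\label{eq: Lower}
\langle\Xi x,y\rangle\ge e_\Xi(x,y)|x_0|^2-I_\Xi(x,y).
\end{equation}
The aim of this section is to bound $I_\Xi$ from above.
\par
Let $S=\{a_1,\dots,a_r\}$, with $a_1=1$, be the group of diamond operators preserving $\cal{O}$. It acts freely on $\cal{O}$, so $r\le d$. When $r$ is large, $\cal{O}$ has fewer diamond translates. We make up for this by averaging the Hecke operators over $S$. Put
$$U=p^{1+\delta},\qquad B=\lfloor dp^{10\delta}\rfloor,\qquad r_n=\min(r,\lfloor B/n\rfloor),$$
$$\Theta=\sum_{n\le B}\frac{e^{-n/U}}{n\,r_n}\sum_{i\le r_n}\dia{a_i}T_n.$$
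We call $\Xi=\sum\xi_{m,a}\Gamma_{m,a}$ admissible if $0\le\Xi\le\Theta$ and every non-zero $\xi_{m,a}$ exceeds $1/(2B)$. Any sum of terms of $\Theta$ is admissible. We put $\kappa(\Xi)=\sum\psi(m)\xi_{m,a}^3$.
\par
Since $1/r_n\le1/r+2n/B$, an admissible $\Xi$ satisfies
$$\sum_a\xi_{m,a}\le\frac2m,\qquad\xi_{m,a}\le\frac2{mr}+\frac2{\sqrt{mB}}.$$
As $r\le B$, it follows that
\begin{equation}\label{eq: Kappa}
\kappa(\Xi)\ll r^{-1}\log p.
\end{equation}

\begin{theorem}\label{Congruence1}
For any admissible $\Xi$ and any subset $\cal{B}\subseteq\cal{O}\times\cal{O}$, we have
$$\sum_{\cal{B}}I_\Xi\le(1+3p^{-\delta})\,|x_0|^2\sum_{\cal{B}}e_\Xi+O\Big(\frac{|\cal{B}|\,h}{B}+p^{1+3\delta}B^2\,r\,\kappa(\Xi)\Big).$$
\end{theorem}

By continuity we may assume that $\Xi$ has rational coefficients. Let $k$ be a sufficiently large and divisible integer, depending on all the other data. Put
$$M=k\lfloor p^{1-2\delta}\rfloor,\qquad R=\lfloor p^{-\delta}M/B\rfloor.$$
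Then $k\le R\le2p^{-\delta}M\xi_{m,a}$ for each component of $\Xi$. Let $H_1,H_2$ be the two pullbacks of $H$ to $X\times X$, and let
$$\cal{L}=k(H_1+H_2)-M\Xi,\qquad W=H^0(X\times X,\cal{L})\subseteq H^0(X,kH)^{\otimes2}.$$
\par
The normalization of $\bb{P}^1_\bb{Z}$ in $X$ is finite over $\bb{P}^1_\bb{Z}$. Hence $H^0(X,kH)$ has a basis consisting of products of a power of $j$ with one of finitely many fixed functions, such that every basis element $f$ satisfies
$$|f|_v\le e^{k\vphi_v}\quad(v\text{ finite}),\qquad|f|_\infty\le C_p\,e^{k\vphi_\infty}.$$
Here $C_p$ does not depend on $k$. We use this basis to identify $H^0(X,kH)^{\otimes2}$ with a power of $\bb{Q}$, with its standard norms $\|\cdot\|_v$, Euclidean at infinity. Every subspace $W'$ then has a height $h(W')\ge0$.

\begin{proposition}\label{Siegel1}
We have $h(W)\ll p^2\log p\cdot M^3\kappa(\Xi)$.
\end{proposition}

\begin{proof}
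We write down integral equations for $W$. Consider the cusps given by $(\bb{G}_m/z^{p\bb{Z}},z)$ and $(\bb{G}_m/z'^{p\bb{Z}},z'^a)$. At this pair of cusps $\Gamma_{m,a}$ has the branch $z'=z^m$. For $F\in H^0(X,kH)^{\otimes2}$, write
$$F\,\Delta(z^p)^k\Delta(z'^p)^k=\sum_{s,s'\ge0}F_{s,s'}z^sz'^{s'}.$$
If $F$ vanishes to order at least $l$ along $\Gamma_{m,a}$, then $\sum\binom{s'}{l}F_{s,s'}z^{s+ms'}$ is the expansion of a holomorphic modular form of weight $24k+2l$ on $\Gamma_1(p)\cap\Gamma_0(m)$. This form is zero exactly when the order is at least $l+1$. If it is not zero, it has at most $(2k+l)\nu\psi(m)$ zeros. So $W$ is defined by the equations
$$\sum_{s+ms'=n}\binom{s'}{l}F_{s,s'}=0\qquad\big(l<M\xi_{m,a},\ n\le(2k+l)\nu\psi(m)\big).$$
For each component there are $O(\nu\psi(m)M^2\xi_{m,a}^2)$ equations, and all have $n\le p^6k$.
\par
For a basis element $f$, the series $f\Delta^k$ has integer coefficients. As a function on $\bb{H}$, it is bounded by $C_p(|\Delta|+|E_4|^3)^k$. Integrating along the line at height $p^{-6}$, we see that its first $p^6k$ coefficients are at most $p^{O(k)}$. Also $\binom{s'}l\le(1+p^{-6})^{s'}p^{6l}\le e^kp^{6l}$. So for large $k$, the logarithm of the norm of each equation is $O(M\xi_{m,a}\log p)$. We conclude by Hadamard's inequality.
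\end{proof}

Let $\cal{B}'$ be the union of the sets $(\dia{a}\times\dia{a})\cal{B}$, where $a$ runs over coset representatives for $S$. This is a disjoint union of $(p-1)/(2r)$ sets. The functions $e_\Xi$ and $I_\Xi$ make sense on $\cal{B}'$ and are unchanged by these translations.

\begin{proposition}\label{Jets1}
The space $W$ surjects onto the direct sum, over the points of $\cal{B}'$, of the jets of $\cal{L}$ of order less than $R$.
\end{proposition}

\begin{proof}
We have $\Xi\le\sum_ii^{-1}\dia{a_i}\mathbf{t}$, with $\mathbf{t}$ as in Theorem \ref{Intersection1}. Also $\xi_{m,a}\Gamma_{m,a}^2\le4\psi(m)^2/m$. Applying Theorem \ref{Intersection1} to the translates of $Z$, we get $\Xi\cdot Z\le p^{1+\delta}\deg Z$ for every irreducible curve $Z$. Since $(H_1+H_2)\cdot Z=\nu\deg Z$, the divisor $\frac k2(H_1+H_2)-M\Xi$ is nef.
\par
Let $\pi$ be the blow-up of $X\times X$ at $\cal{B}'$, with exceptional divisor $\cal{E}$. Let $\cal{D}$ be the union of the diamond translates of $\cal{O}$, so that $\cal{B}'\subseteq\cal{D}\times\cal{D}$. The divisors $\pi^*(\cal{D}\times X)-\cal{E}$ and $\pi^*(X\times\cal{D})-\cal{E}$ are effective and have no common component. Hence $\nu^{-1}|\cal{D}|\,\pi^*(H_1+H_2)-\cal{E}$ is nef.
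\par
Now $(R+1)|\cal{D}|\le k\nu/4$. So for large $k$, the divisor $\pi^*(\cal{L}-K_{X\times X})-(R+1)\cal{E}$ is nef and big. By Kawamata--Viehweg vanishing, $H^1(\pi^*\cal{L}-R\cal{E})=0$, which gives the surjectivity.
\end{proof}

We next estimate these jets. Let $(x,y)\in\cal{B}'$, and take the local coordinates $u=j-j(x)$ and $u'=j-j(y)$ on the two factors. Two non-CM curves are linked by at most one cyclic isogeny up to sign. So at most one branch of $\Xi$ passes through $(x,y)$, and it has the form $u'=\omega(u)$. Put $e=Me_\Xi(x,y)$, and for $F\in W$ write
$$F=(u'-\omega(u))^e\sum_{\alpha,\beta}\lambda_{\alpha,\beta}(F)\,u^\alpha u'^\beta,$$
omitting the first factor if $e=0$. We order the linear forms $\lambda_{\alpha,\beta}$ with $\alpha+\beta<R$ first by $\alpha+\beta$, and then by $\alpha$.

\begin{proposition}\label{Local1}
Let $\|\lambda_{\alpha,\beta}\|_v$ be the norm of $\lambda_{\alpha,\beta}$ on the common kernel of the preceding forms at $(x,y)$. Then
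$$\sum_v\log\|\lambda_{\alpha,\beta}\|_v\le Me_\Xi(x,y)|x_0|^2-(1-2p^{-\delta})MI_\Xi(x,y)+O(Rh).$$
\end{proposition}

\begin{proof}
Let $F\in W\otimes\bb{C}_v$ lie in this kernel, with $\|F\|_v=1$ and $\lambda_{\alpha,\beta}(F)\ne0$. Let $f\in H^0(X,kH)$ be the coefficient of $u^\alpha$ in $F$, a function of the second variable. Cauchy's estimate on the disc of radius $\rho_v(x)$ gives
$$\sup\,(\log|f|_v-k\vphi_v)\le k\vphi_v(x)-\alpha\log\rho_v(x)+O(k\mathbf{1}_{v=\infty}).$$
By our ordering, the expansion of $f$ at $y$ starts with $\lambda_{\alpha,\beta}(F)\,u'^{e+\beta}$. At each point $y'\ne y$ of $\Gamma_{m,a}x$, the function $f$ vanishes to order at least $M\xi_{m,a}-\alpha\ge(1-2p^{-\delta})M\xi_{m,a}$.
\par
We apply \eqref{eq: Jensen} and let the variable tend to $y$. There are $k\nu$ zeros in all, and $g_v+c_v\ge0$ off the diagonal. We get
\begin{multline*}
\log|\lambda_{\alpha,\beta}(F)|_v\le k\vphi_v(x)+k\vphi_v(y)-\alpha\log\rho_v(x)-(e+\beta)g_v(y,y)\\
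-(1-2p^{-\delta})M\sum_{y'\in\Xi x,\ y'\ne y}\big(g_v(y',y)+c_v\big)+k\nu c_v+O(k\mathbf{1}_{v=\infty}).
\end{multline*}
We sum this over $v$, using \eqref{eq: Radius}, the bound $\nu c\ll\log p$, and $-i(y,y)\le|x_0|^2\le3h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Congruence1}]
If $\lambda$ is a non-zero linear form on a subspace $W'$, then
$$h(\ker\lambda)=h(W')+\sum_v\log\|\lambda\|_v.$$
We apply this successively to all the forms $\lambda_{\alpha,\beta}$ at all points of $\cal{B}'$, working over a number field containing these points. By Proposition \ref{Jets1}, each form is non-zero on the kernel of the previous ones. Restricting a form to a smaller subspace can only lower its norms. The last kernel has non-negative height, so Proposition \ref{Local1} gives
$$\frac{p-1}{2r}\binom{R+1}2\sum_{\cal{B}}\Big((1-2p^{-\delta})MI_\Xi-Me_\Xi|x_0|^2-O(Rh)\Big)\le h(W).$$
We now use Proposition \ref{Siegel1} together with $M/R\asymp p^\delta B$.
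\end{proof}

The last input is that there are not too many isogenies between conjugates.

\begin{proposition}\label{Isogenous1}
We have $\sum_{\cal{O}\times\cal{O}}e_\Theta\ll dp^{\delta/2}$.
\end{proposition}

\begin{proof}
Let $\Omega$ be the set of conjugates of $j(x_0)$ in the isogeny class of $j(x_0)$. Let $N_m$ count those linked to $j(x_0)$ by a cyclic isogeny of degree $m$. It is enough to show that $\sum_{m\le B}N_m/m\ll p^{\delta/2}$.
\par
The stabilizer of $\Omega$ in the Galois group acts transitively on $\Omega$ and preserves degrees of isogenies. The isogeny class is a restricted product of Bruhat--Tits trees, on which the adjacency operator for degree $m$ has $\ell^2$-norm at most $\sigma_0(m)\sqrt m$. Testing it on the indicator function of $\Omega$ gives $N_m\le\sigma_0(m)\sqrt m$.
\par
By composing isogenies, the classes modulo squares of the $m$ with $N_m\ne0$ form a group, of order at most $d$. So there is a set $\cal{P}$ of at most $\log_2d$ primes such that the squarefree representative $q$ of each class is determined by its prime factors in $\cal{P}$. Hence
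$$\sum_qq^{-1/2}\le\prod_{\ell\in\cal{P}}(1+\ell^{-1/2})\le\exp\big(2\sqrt{\log_2d}\big).$$
Writing $m=ql^2$ and using the divisor bound finishes the proof.
\end{proof}

\section{Ruling out large heights}
We keep the notation of Section \ref{sec: congruences}, and let $D=\sum_{x\in\cal{O}}x$. We will bound $\langle\Theta D,D\rangle$ from both sides. The upper bound comes from the following theorem of Kato \cite[Corollary 14.3]{Kat04}, combined with Shimura's theorem \cite{Shi77} that the vanishing of $L(f,1)$ is invariant under Galois conjugation of $f$.

\begin{theorem}\label{Kato1}
Let $f\in S_2(\Gamma_1(p))$ be a newform with $L(f,1)\ne0$. Then the associated quotient $A_f$ of $J$ has finitely many rational points.
\end{theorem}

\begin{proposition}\label{Upper1}
We have $\langle\Theta D,D\rangle\le O(p^{-8\delta}dh)$.
\end{proposition}

\begin{proof}
All eigenforms of level $p$ are new, so the $T_n$ are normal operators for the height pairing, with eigenvalues $a_n(f)$. By the functional equation, both
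$$\sum_{n\ge1}\frac{a_n(f)}ne^{-n/U}-L(f,1)\qquad\text{and}\qquad\sum_{n\ge1}a_n(f)e^{-n/U}$$
are $O(e^{-p^\delta})$. The class of $D$ lies in $J(\bb{Q})\otimes\bb{R}$ and $|D|^2\le3d^2h$. So Theorem \ref{Kato1} and the first estimate give
\begin{equation}\label{eq: Moment}
\sum_{n\ge1}\frac{e^{-n/U}}n\langle T_nD,D\rangle=O(h/p).
\end{equation}
Since $S$ fixes $D$, the terms with $n\le B$ add up to $\langle\Theta D,D\rangle$.
\par
To handle the other terms, let $x,y\in\cal{O}$. The second estimate gives $\sum_ne^{-n/U}\langle T_nx,y\rangle=O(h)$. By Faltings' isogeny inequality, the points of $T_nx$ have height $O(h+\log n)$. Hence \eqref{eq: Pairing} gives
$$I_{T_n}(x,y)=e_{T_n}(x,y)|x_0|^2-\langle T_nx,y\rangle+O\big(\sigma_1(n)(h+\log n)/p^2\big).$$
The isogenies carrying $x$ to $y$ are multiples of one isogeny by integers in a single class modulo $p$. Thus $\sum_ne^{-n/U}e_{T_n}(x,y)=O(1)$, and we obtain
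$$\sum_{n\ge1}e^{-n/U}I_{T_n}(x,y)\ll h+U^2h/p^2\ll p^{2\delta}h.$$
By \eqref{eq: Lower}, the terms of \eqref{eq: Moment} with $n>B$ add up to at least $-O(d^2p^{2\delta}h/B)$, as desired.
\end{proof}

\begin{proposition}\label{Lower1}
If $h\ge dp^{1+\eps}$, then $\langle\Theta D,D\rangle\ge dh/15$.
\end{proposition}

\begin{proof}
Let $\eta=e^{-1/U}$. As $r_1=r$, we may write $\Theta=\Theta_1+\Theta_2$, where $\Theta_1=\frac\eta r\sum_{a\in S}\dia{a}$ and $\Theta_2$ consists of the terms with $n\ge2$. Note that
$$\cal{R}:=d^2h/B+p^{1+4\delta}B^2\ll p^{-10\delta}dh.$$
By \eqref{eq: Kappa}, the error term in Theorem \ref{Congruence1} is always $O(\cal{R})$. We apply that theorem three times, each time together with \eqref{eq: Lower}.
\par
First take $\Xi=\Theta_2$ and $\cal{B}=\cal{O}\times\cal{O}$. With Proposition \ref{Isogenous1}, we get
$$\langle\Theta_2D,D\rangle\ge-O(p^{-\delta/2}dh).$$
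Next take $\Xi=\Theta_1$ and let $\cal{B}$ be the set of pairs with $y\notin Sx$. Here $e_\Xi$ vanishes, so $\sum_\cal{B}\langle\Theta_1x,y\rangle\ge-O(\cal{R})$.
\par
The pairs with $y\in Sx$ contribute
$$r\sum_{x\in\cal{O}}\langle\Theta_1x,x\rangle=\eta d|x_0|^2+r\sum_{x\in\cal{O}}\langle\Theta_3x,x\rangle,\qquad\Theta_3=\frac\eta r\sum_{a\in S,\ a\ne1}\dia{a}.$$
We finally take $\Xi=\Theta_3$ and let $\cal{B}$ be the diagonal. Again $e_\Xi$ vanishes, and now $\kappa(\Xi)\le r^{-2}$. So the last term is at least $-O(rdh/B+p^{1+3\delta}B^2)$, which is $-O(\cal{R})$. Since $\eta|x_0|^2\ge h/14$ by Proposition \ref{SelfPairing1}, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{IntroTheorem2}]
We may assume that $\eps$ is small. If $h(j(x))>dp^{1+\eps}$, then Propositions \ref{Upper1} and \ref{Lower1} contradict each other for large $p$. This proves the upper bound.
\par
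For the lower bound, write $h=h(x)$. Masser's estimate $p\ll d(1+h)^{1/2}(1+h+\log d)$ \cite{Mas89} shows that $h\ge\log p$. By \eqref{eq: Cusp}, we then have $h_\fc(x)\ll w_\fc h/p^2$ for every cusp. So the cusps of width $1$ contribute $O(h/p)$ to $\sum_\fc h_\fc(x)=h+O(1)$. At most $d$ of the rational cusps have a disc containing a complex conjugate of $x$, and these contribute $O(dh/p)$.
\par
Hence $x$ lies in the disc around some rational cusp $\fc$ at a finite place of $\bb{Q}(x)$. Its coordinate $z$ is then a non-zero element of the maximal ideal of the completion at that place. This gives $(\log2)/d\le h_\fc(x)/p\ll h/p^2$, as desired.
\end{proof}

\begin{proof}[Proof of Theorem \ref{IntroTheorem1}]
Let $\eps'$ be small in terms of $\eps$. Suppose that $p>d^{1+\eps}$ and that $p$ is large. The pair $(E,P)$ defines a point of $X_1(p)$ of degree at most $d\le p^{1-\eps'}$, so Theorem \ref{IntroTheorem2} gives
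$$p^2/d\ll h(j(E))\le dp^{1+\eps'}.$$
Thus $p\ll d^{2/(1-\eps')}$, and so $h(j(E))\ll d^{3+\eps/2}$. As $h(j(E))\ge d^{3+\eps}$, this bounds $d$, and hence $p$, in terms of $\eps$. All constants in the proof are effective.
\end{proof}

\end{document}
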